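\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_\tau}
\newcommand{\pz}{\partial_z}
\newcommand{\DD}{\mathcal D_0^{1,2}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Existence, Uniqueness and Steady Streaming\\ of Regular Time-Periodic Viscous Flow\\ around an Oscillating Body at Large Reynolds Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
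\maketitle

\begin{abstract}
We construct smooth time-periodic solutions of the three-dimensional Navier--Stokes equations, at arbitrarily large Reynolds number, outside a rigid body of any smooth shape. The body translates with velocity $\bar\xi+\eps^{-1}\zeta(t/\eps^2)$, where $\zeta$ is periodic, $\eps$ is small and the net velocity $\bar\xi$ is arbitrary. The only hypothesis is that the flat Stokes layer has no neutral mode with the period of the motion. For harmonic oscillations along a line we verify it up to streaming Reynolds number $100$, and for suitable waveforms we verify it with arbitrarily strong streaming. As $\eps\to0$, the averaged flows converge, along subsequences, to solutions of the nonlinear steady streaming problem with the Rayleigh--Schlichting slip condition. If $\bar\xi\ne0$, the solutions have a wake, and they are locally unique whenever the limit is non-degenerate.
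\end{abstract}

\section*{Introduction}
Let a rigid body $\mathscr B$ move time-periodically in a Navier--Stokes liquid that fills its exterior $\Omega$. Galdi and Silvestre \cite{GS} proved that the liquid admits a periodic weak motion for data of any size, and a strong one for small data. For translations with velocity $\xi(t)$, Galdi \cite{G1,G2} obtained regular solutions, their uniqueness, and their spatial decay, which exhibits a wake if the average $\bar\xi$ of $\xi$ is not zero. Other approaches, and extensions to rotating or deforming bodies, are found in \cite{GK,EK,G3,G4,Hi,ES}. In all these constructions of regular solutions the oscillation of $\mathscr B$ has small Reynolds number. For large data there are conditional regularity criteria \cite{E2}.

A main motivation of this theory is \emph{steady streaming}, the generation of a mean flow by an oscillation with zero mean. In \cite{G1} it appears as the steady character of the far field. The classical theory of streaming, however, concerns large Reynolds numbers \cite{Ri2}. With unit viscosity, its regime is
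\[
\xi=\bar\xi+\eps^{-1}\zeta(\tau),\qquad \tau=t/\eps^2,\qquad \eps\ll1,
\]
where $\zeta$ is smooth and $2\pi$-periodic with zero average. The Reynolds number is of order $\eps^{-1}$. The amplitude of the displacement and the thickness of the boundary layer are both of order $\eps$. The equations in the body frame are
\begin{equation}\label{NS}
\begin{gathered}
\eps^{-2}\pt u+(u-\xi)\cdot\nabla u=\Delta u-\nabla p,\qquad \Div u=0\quad\text{in }\Omega\times\T,\\
u=\xi\quad\text{on }\partial\Omega\times\T,\qquad u\to0\quad\text{as }|x|\to\infty,
\end{gathered}
\end{equation}
with $\T=\R/2\pi\mathbb Z$. Formal expansions going back to Rayleigh \cite{Ra} and Schlichting \cite{Sc}, and developed in \cite{LH,Ny,Ri1,CL,Ri2,IM}, predict the following picture. To leading order, $u$ is a potential flow corrected by a Stokes layer. Its average forgets the no-slip condition and approaches a solution of
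\begin{equation}\label{lim}
\begin{gathered}
(V-\bar\xi)\cdot\nabla V+\curl V\times V_S=\Delta V-\nabla Q,\qquad \Div V=0\quad\text{in }\Omega,\\
V=\bar\xi+V_R\quad\text{on }\partial\Omega,\qquad V\to0\quad\text{as }|x|\to\infty.
\end{gathered}
\end{equation}
The slip velocity $V_R$ and the Stokes drift $V_S$ are explicit and quadratic in $\zeta$; see \eqref{VR}. To our knowledge, neither this picture nor the existence of regular solutions of \eqref{NS} in this regime has been proved. The averaging theorems of \cite{Le,Kh} treat a different situation, that of rapidly oscillating body forces in a bounded domain.

Our purpose is to prove both statements, for every smooth body and every $\bar\xi$. We replace smallness of the data by a spectral condition (N), stated in Section 2: the Orr--Sommerfeld equation of the flat Stokes layer has no nonzero periodic solution. For harmonic oscillations along a line, (N) holds when the streaming Reynolds number $R_s$ is below a constant $R_*$ that does not depend on the body. We prove that $R_*>100$. The computations of \cite{BB}, which we do not use, indicate that $R_*$ is at least of order $10^6$. We also exhibit waveforms that satisfy (N) and have arbitrarily large $V_R$.

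Under (N), Theorem \ref{T1} shows that \eqref{NS} has a smooth solution for all small $\eps$. This solution is \emph{laminar}, in the sense that it differs from the classical leading term by less than a fixed fraction of the maximal speed of $\mathscr B$. Moreover, the averages of \emph{all} laminar solutions accumulate only at solutions of \eqref{lim}. For $\bar\xi\neq0$, Theorem \ref{T2} adds strong convergence, the wake decay found in \cite{G2} for small data, and uniqueness near every non-degenerate solution of \eqref{lim}. We do not treat non-laminar solutions, stability, or the case where (N) fails. For $\bar\xi=0$ we obtain neither uniqueness nor a rate of spatial decay.

The method rests on an estimate for the linearized problem that is uniform in $\eps$. The energy relation contains two terms as large as the dissipation. The first is the energy production in the boundary layer. We show that it vanishes in the limit, by blowing up at a well-chosen boundary point and applying a Liouville theorem that follows from (N). The second is the production by the oscillating strain of the potential flow. It has a nonzero limit, which we compute and then cancel by building the Stokes drift into the extension of the boundary data. Time regularity comes from testing with the Hilbert transform, a device due to Kaplan \cite{Ka}.

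Section 1 contains notation and known lemmas. In Section 2 we discuss (N) and construct an approximate solution. Section 3 is devoted to the linear problem, and its results are combined in Proposition \ref{P}. The nonlinear problem is solved in Section 4.

\section{Preliminaries}
Let $\Omega\subset\R^3$ be an exterior domain with connected boundary $\Sigma$ of class $C^\infty$. Put $\Omega_R=\Omega\cap\{|x|<R\}$ and $d(x)=\operatorname{dist}(x,\Sigma)$. In a collar $\{d<2d_0\}$, the nearest point $\sigma(x)\in\Sigma$ and the normal $n=\nabla d$ are smooth. We fix a smooth cut-off function $\chi=\chi(d)$, supported in the collar and equal to $1$ for $d\le d_0$. We choose the axes so that $\bar\xi=\lambda e_1$, $\lambda\ge0$.

The norm of $L^q(\Omega)$ is $\|\cdot\|_q$, and $(\cdot,\cdot)$ is the $L^2$ product. By $\mathcal D$ we denote the smooth solenoidal fields with compact support in $\Omega$. Its completion $\DD$ in the norm $\|\nabla\cdot\|_2$ consists of all solenoidal $w\in L^6$ with $\nabla w\in L^2$ and zero trace. We put $\mathcal V=\DD\cap L^2$. The Helmholtz projector is $P$, and $\mathcal A=-P\Delta$ is the Stokes operator. For solenoidal fields,
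\[
[X,Y]:=X\cdot\nabla Y-Y\cdot\nabla X=\curl(Y\times X).
\]

The circle $\T$ carries the normalized measure, and $L^r(B)$ means $L^r(\T;B)$. A bar denotes the average over $\T$, and a star on a complex quantity denotes its conjugate. For $w=\sum_m\hat w_me^{im\tau}$ we set $w^\sharp=w-\bar w$, and $Jw$ is the primitive of $w^\sharp$ with zero average. We write
\[
\la u,w\ra=\overline{(u,w)},\qquad \|w\|^2=\la w,w\ra,\qquad \|w\|_{L^\infty}=\operatorname*{ess\,sup}_{\Omega\times\T}|w| .
\]
The Hilbert transform $\mathcal H$ multiplies $\hat w_m$ by $i\operatorname{sgn}m$. It is real and skew-symmetric, and
\begin{equation}\label{Hil}
\la\pt w,\mathcal Hw\ra=\sum_m|m|\,\|\hat w_m\|_2^2 .
\end{equation}
For vector fields $w,f$ and a tensor field $F$ we introduce the following functions of $x$ and the corresponding norms:
\begin{align*}
e_\eps(w)&=\overline{|\nabla w|^2}+\eps^{-2}\sum_m|m|\,|\hat w_m|^2,&\|w\|_E^2&=\int_\Omega e_\eps(w),\\
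e_\eps'(f,F)&=d^2|\bar f|^2+\min(d,\eps)^2\,\overline{|f^\sharp|^2}+\overline{|F|^2},&\|(f,F)\|_*^2&=\int_\Omega e'_\eps(f,F).
\end{align*}
We omit $F$ when it is zero. Note that $\|w^\sharp\|\le\eps\|w\|_E$. Rellich's theorem and truncation of the Fourier series show that, for a ball $B$,
\begin{equation}\label{cpt}
L^2(W^{1,2}(B))\cap H^{1/2}(\T;L^2(B))\ \text{ is compactly embedded in }L^2(B\times\T).
\end{equation}
Unless otherwise stated, constants depend only on $\Omega,\bar\xi,\zeta$, and $0<\eps\le1$.

The following four lemmas are known. For the first two see \cite[Chapters II, III, V and Section X.4]{Gb} and \cite[Lemma 1]{He}.

\begin{lemma}\label{Lineq}
If $w\in\DD$, then $\|w\|_6+\|w/d\|_2\le C\|\nabla w\|_2$. If also $(\nabla w,\nabla\varphi)=(G,\varphi)$ for all $\varphi\in\mathcal D$, with $G\in L^2$, then
\[
\|D^2w\|_2\le C(\|G\|_2+\|\nabla w\|_2),\qquad \|w\|_\infty^2\le C\|\nabla w\|_2\,(\|D^2w\|_2+\|\nabla w\|_2).
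\]
\end{lemma}

It follows that the functional $\ell(\varphi):=\la f,\varphi\ra+\la F,\nabla\varphi\ra$ satisfies
\begin{equation}\label{dual}
|\ell(\varphi)|\le C\|(f,F)\|_*\|\varphi\|_E,\qquad\varphi\in L^2(\DD).
\end{equation}

\begin{lemma}\label{Lext}
There is a linear operator, continuous in $C^\infty$, that extends smooth fields on $\Sigma$ with zero flux to smooth solenoidal fields on $\overline\Omega$ with a fixed bounded support. Each such boundary field also has a smooth solenoidal extension $Z$ of bounded support (a Hopf extension) with $|(\varphi\cdot\nabla Z,\varphi)|\le\frac12\|\nabla\varphi\|_2^2$ for all $\varphi\in\DD$.
\end{lemma}

\begin{lemma}[\cite{G07}]\label{LX}
Let $g\in\DD$ and $|\partial_1g|_{-1}:=\sup_{0\ne\varphi\in\mathcal D}(\partial_1g,\varphi)/\|\nabla\varphi\|_2<\infty$. Then
\[
\|g\|_4^4\le C\,(|\partial_1g|_{-1}+\|\nabla g\|_2)\,\|\nabla g\|_2^3,\qquad C=C(\Omega),
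\]
and the continuous extension of $(\partial_1g,\cdot)$ to $\DD$ vanishes at $g$.
\end{lemma}

\begin{lemma}[{\cite[Theorem 4.5]{E1}}]\label{LE}
Let $\lambda>0$, and let $u$ be a time-periodic solution of $\partial_tu-\lambda\partial_1u+u\cdot\nabla u=\Delta u-\nabla p+f$, $\Div u=0$ in $\R^3$, with $f$ smooth and of compact spatial support. If $u\in L^2(\DD(\R^3))$ and $u^\sharp\in L^\infty(L^2)\cap L^r(L^r)$ for some $r\in(5,\infty)$, then
\begin{equation}\label{wake}
\sup_{x,t}\ (1+|x|)\big(1+\lambda(|x|+x_1)\big)|u(x,t)|<\infty .
\end{equation}
\end{lemma}

\section{On the Stokes Layer and the Approximate Solution}
Let $\phi_0(\cdot,\tau)$ be harmonic in $\Omega$ and vanish at infinity, with $\partial_n\phi_0=\zeta(\tau)\cdot n$ on $\Sigma$. The flux is zero, so $D^j\phi_0=O(|x|^{-2-j})$. Put
\[
h=\nabla\phi_0-\zeta,\qquad X=Jh,\qquad a=h|_\Sigma .
\]
The field $h$ is solenoidal, irrotational and tangent to $\Sigma$, and $\bar h=0$. The \emph{Stokes layer} is
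\[
S(\sigma,z,\tau)=\sum_{m\ne0}\hat a_m(\sigma)\,(1-e^{-\kappa_mz})\,e^{im\tau},\qquad \kappa_m^2=im,\quad\re\kappa_m>0,
\]
for $\sigma\in\Sigma$ and $z\ge0$. The classical leading term of the flow is
\begin{equation}\label{U0}
U^0=\eps^{-1}\big[\nabla\phi_0+\chi\,(S-a)(\sigma(x),d(x)/\eps,\tau)\big].
\end{equation}
With $\nabla_ab$ the tangential part of $a\cdot\nabla b$, the coefficients of \eqref{lim} are
\begin{equation}\label{VR}
V_R=-\sum_{m\ge1}\frac1m\re\big[\nabla_{\hat a_m}\hat a_m^*+(2-3i)\,\hat a_m^*\Div_\Sigma\hat a_m\big],\qquad
V_S=\overline{X\cdot\nabla h}=\tfrac12\overline{[X,h]}.
\end{equation}
Being an average of brackets, $V_S$ is solenoidal and tangent to $\Sigma$. Also, $D^jV_S=O(|x|^{-4-j})$.

Our hypothesis is the following, where $D_k=\pz^2-|k|^2$.

\medskip\noindent{\bf Condition (N).} \emph{For every $\sigma\in\Sigma$ and every real vector $k\ne0$ tangent to $\Sigma$ at $\sigma$, the only complex-valued distributional solution of}
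\begin{equation}\label{OS}
(\pt+ik\cdot S-D_k)D_k\alpha-i(k\cdot\pz^2S)\,\alpha=0,\qquad\alpha\in L^2(\T;W_0^{2,2}(0,\infty)),
\end{equation}
\emph{is $\alpha=0$.}\medskip

This condition does not involve $\eps$ or $\bar\xi$. We give two explicit criteria, based on the energy method; for a numerical study of that method see \cite{KD}.

\begin{lemma}\label{LN}
Condition {\rm(N)} holds in each of the following cases:
\[
{\rm(a)}\ \ \sup_{\sigma,\tau}\int_0^\infty z|\pz S|\,dz\le16;\qquad\qquad{\rm(b)}\ \ \sup_{\sigma,z,\tau}z^2|\pz S|\le\tfrac12 .
\]
\end{lemma}
\begin{proof}
In this proof $\|\cdot\|_2$ is the norm of $L^2(0,\infty)$. Pairing \eqref{OS} with $\alpha$ and taking the real part gives
\begin{equation}\label{OSen}
\overline{\|D_k\alpha\|_2^2}=\overline{\int_0^\infty(k\cdot\pz S)\,\im(\alpha^*\pz\alpha)\,dz}.
\end{equation}
In case (b), Hardy's inequality bounds the integral by $2|k|\|\pz\alpha\|_2\|\pz^2\alpha\|_2\le2^{-1/2}\|D_k\alpha\|_2^2$. Hence $\alpha=0$.

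In case (a), put $g=(\pz+|k|)^2\alpha$. By Plancherel's theorem, $\|g\|_2=\|D_k\alpha\|_2$. Moreover,
\[
\alpha(z)=\int_0^zse^{-|k|s}g(z-s)\,ds,\qquad(\pz+|k|)\alpha(z)=\int_0^ze^{-|k|s}g(z-s)\,ds .
\]
Orthonormalizing the two real kernels in $L^2(0,z)$, we find $|\im(\alpha^*\pz\alpha)|\le\frac12\Gamma^{1/2}\|g\|_2^2$, where $\Gamma$ is their Gram determinant. With $y=2|k|z$, one computes $\Gamma=z^2\Phi(y)/(4|k|^2)$, where
\[
\Phi(y)=e^{-y}\,\frac{2\cosh y-2-y^2}{y^2}=\sum_{j\ge1}\frac{2}{(2j+1)(2j+2)}\,\frac{e^{-y}y^{2j}}{(2j)!}.
\]
The first coefficient is $\frac1{10}+\frac1{15}$ and the others are at most $\frac1{15}$. Therefore
\[
\Phi(y)\le\tfrac1{20}y^2e^{-y}+\tfrac1{15}e^{-y}(\cosh y-1)\le\tfrac15e^{-2}+\tfrac1{30}<\tfrac1{16}.
\]
Thus $|k|\,|\im(\alpha^*\pz\alpha)|\le c\,z\|D_k\alpha\|_2^2$ with a number $c<\frac1{16}$, and \eqref{OSen} gives $\alpha=0$.
\end{proof}

\begin{remark}[Oscillations along a line]\label{Rline}
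Let $\zeta=\beta(\tau)e$ with $0\ne e\in\R^3$ and $\beta\not\equiv0$. Then $a=\beta(\tau)a_e(\sigma)$ and
\[
V_S=0,\qquad V_R=-c_\beta\,(\nabla_{a_e}a_e+2a_e\Div_\Sigma a_e),\qquad c_\beta=\sum_{m\ge1}|\hat\beta_m|^2/m .
\]
So \eqref{lim} is the steady Navier--Stokes problem with a slip velocity. For the unit ball, $|e|=1$ and $\beta=\cos\tau$, one recovers the classical value $V_R=-\frac{45}{32}\sin2\vartheta\,e_\vartheta$ \cite{Ri1}.

(i) Let $\beta=\cos\tau$ and $R_s:=\max_\Sigma|a_e|^2$. In dimensional terms, $R_s$ is the square of the largest slip speed of the potential flow, divided by viscosity and angular frequency. Equation \eqref{OS} depends only on $|k|$ and on $A=k\cdot a_e/|k|$, and $A^2\le R_s$. Let $R_*\le\infty$ be the infimum of the values $A^2$ for which \eqref{OS} has a nonzero solution for some $|k|>0$. This is a universal constant, and (N) holds if $R_s<R_*$. Now $\pz S=a_ee^{-z/\sqrt2}\cos(\tau+\frac\pi4-\frac z{\sqrt2})$, and
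\[
\int_0^\infty ze^{-z/\sqrt2}dz=2,\qquad\int_0^\infty ze^{-z/\sqrt2}\cos^2\big(\tau+\tfrac\pi4-\tfrac z{\sqrt2}\big)dz\le\tfrac65 .
\]
By Schwarz's inequality, $\int z|\pz S|\,dz\le(12/5)^{1/2}|a_e|$. Lemma \ref{LN}(a) gives $R_*\ge320/3>100$.

(ii) Let $\beta=c\sum_{j=1}^M2^j\cos(4^j\tau)$. Then $z^2|\pz S|\le c|a_e|\sum_j(2^jz)^2e^{-2^jz/\sqrt2}\le Cc$ uniformly in $M$, while $c_\beta=Mc^2/4$. By Lemma \ref{LN}(b), for any body, every positive value of $c_\beta$ is attained by an oscillation that satisfies (N).

(iii) The slip $V_R$ never vanishes identically. Indeed,
\[
\Div_\Sigma(|a_e|^{1/2}a_e)=\tfrac12|a_e|^{-3/2}a_e\cdot(\nabla_{a_e}a_e+2a_e\Div_\Sigma a_e).
\]
Write $\phi_0=\beta\phi_e$, so that $a_e$ is the surface gradient of $\phi_e-e\cdot x$. If $V_R\equiv0$, multiplication by this function gives $\int_\Sigma|a_e|^{5/2}=0$. Then $\phi_e-e\cdot x$ is constant on $\Sigma$, and $\|\nabla\phi_e\|_2^2=-\int_\Sigma(e\cdot x)(e\cdot n)=-|e|^2|\mathscr B|<0$, which is absurd.
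\end{remark}

The Stokes drift enters through the following identity. For $\nabla g\in L^2(\Omega)$ put
\[
Y_g=-P(\curl g\times X).
\]

\begin{lemma}\label{Ldrift}
For all $\varphi\in\DD$ we have $\la Y_g,[\varphi,h]\ra=(\curl g\times V_S,\varphi)$. If $g\in\DD$, then $\la Y_g,[g,h]\ra=(g\cdot\nabla V_S,g)$.
\end{lemma}
\begin{proof}
Both sides of the first identity are continuous in $\varphi\in\DD$, so we may take $\varphi\in\mathcal D$. Then $[\varphi,h]\in\mathcal D$ for each $\tau$, and
\[
\la Y_g,[\varphi,h]\ra=-\la\curl g,X\times[\varphi,h]\ra=-\la g,[[\varphi,h],X]\ra .
\]
The sum $[[\varphi,h],X]+[[\varphi,X],h]=\pt[[\varphi,X],X]$ has zero average. By Jacobi's identity, the difference of the same two terms is $[\varphi,[h,X]]$. Hence $\overline{[[\varphi,h],X]}=-[\varphi,V_S]=-\curl(V_S\times\varphi)$, which proves the first identity. The second follows by integrating
\[
(\curl g\times V_S)\cdot g=\tfrac12V_S\cdot\nabla|g|^2-(g\cdot\nabla g)\cdot V_S
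\]
by parts.
\end{proof}

Next we put the classical two-term expansion in an exactly solenoidal form. Set
\[
\mathcal N(U)=\eps^{-2}\pt U+(U-\xi)\cdot\nabla U-\Delta U .
\]
The steady field $W$ below is only an extension of the boundary data of \eqref{lim}. It is not a solution.

\begin{lemma}\label{Lapp}
There are smooth solenoidal fields $W(x)$, $W_1(x,\tau)$, $\nabla\phi_1(x,\tau)$, independent of $\eps$, and a smooth solenoidal field $U_b$ supported in the collar, such that
\[
U:=U_o+U_b,\qquad U_o:=\eps^{-1}\nabla\phi_0+\nabla\phi_1+W+\eps W_1,
\]
equals $\xi$ on $\Sigma$ and has the following properties.
\begin{itemize}
\item[\rm(a)] $\bar\phi_1=0$ and $D^j\phi_1=O(|x|^{-2-j})$. The field $W_1$ has bounded support. The field $W+V_S$ is a Hopf extension of $\bar\xi+V_R+V_S$.
\item[\rm(b)] $|U-U^0|\le C$, and $\eps|U_b|+\eps^2|\nabla U_b|+|\bar U_b|+\eps|\nabla\bar U_b|\le Ce^{-d/2\eps}$.
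\item[\rm(c)] $\mathcal N(U)+\nabla\Pi=-f_\eps$, where $\Pi$ is smooth, $\nabla\Pi=O(|x|^{-3})$ for fixed $\eps$, and
\begin{gather*}
f_\eps=\eps^{-1}f^0+f^1+r_\eps,\qquad f^0=-\pt W_1-\curl W\times h,\\
f^1=\Delta W-\curl W\times(W-\bar\xi+\nabla\phi_1)-\curl W_1\times h .
\end{gather*}
The remainder $r_\eps$ has a fixed bounded support, and $|r_\eps|\le C(\eps+\eps^{-1}e^{-d/4\eps})$.
\end{itemize}
\end{lemma}
\begin{proof}
Call \emph{profile} a smooth function $B(\sigma,z,\tau)$ all of whose derivatives, including $B$ itself, are $O(e^{-z/2})$. We extend it to $\Omega$ as $\chi B(\sigma(x),z,\tau)$, and denote by $B^\eps$ its value at $z=d(x)/\eps$. Put $\mathcal IB=\int_z^\infty B\,dz'$. For a tangential profile let $KB=\curl_x(n\times\mathcal IB)$. Then
\[
(B+\eps KB)^\eps=\eps\curl\big[(n\times\mathcal IB)^\eps\big],\qquad n\cdot KB=\Div_\Sigma\mathcal IB\quad\text{on }\Sigma .
\]
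In particular, $(B+\eps KB)^\eps$ is solenoidal.

\emph{Construction.} Let $B_0=S-a$. Let $\phi_1$ be the decaying harmonic function with $\partial_n\phi_1=-n\cdot KB_0|_{z=0}$ on $\Sigma$. This datum has zero flux and zero average. Define
\[
N=-\int_0^z\Div_\Sigma S\,dz',\qquad G=S\cdot\nabla S-a\cdot\nabla a+(N-\Delta d)\,\pz S ,
\]
where the gradients are taken along $\Sigma$ at fixed $z$. Then $G$ is a profile. Let $B_1$ be the tangential profile with
\[
(\pt-\pz^2)B_1=-G_{\tan},\qquad B_1^\sharp|_{z=0}=-(\nabla\phi_1+KB_0)|_{z=0}\quad\text{on }\Sigma .
\]
The boundary datum is tangential by the choice of $\phi_1$. The modes $m\neq0$ are obtained from the Dirichlet Green function of $im-\pz^2$, and they have the required decay because $\re\kappa_m\ge1/\sqrt2$. The average is $\bar B_1=\mathcal I^2\bar G_{\tan}$.

We claim that $\bar B_1|_{z=0}=\int_0^\infty z\bar G_{\tan}\,dz=-V_R$. With $s_m=1-e^{-\kappa_mz}$ and $t_m=\int_0^zs_m\,dz'$,
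\[
\bar G_{\tan}=\sum_{m\neq0}\big[(|s_m|^2-1)\nabla_{\hat a_m}\hat a_m^*-t_m\,\pz s_m^*\ \hat a_m^*\Div_\Sigma\hat a_m\big].
\]
The claim follows from \eqref{VR} and the elementary integrals
\[
\int_0^\infty z(|s_m|^2-1)\,dz=\frac1{2|m|},\qquad\int_0^\infty z\,t_m\,\pz s_m^*\,dz=\frac{3i}{2m}-\frac1{|m|}.
\]

The field $\bar\xi+V_R+V_S$ has zero flux through $\Sigma$, so we can define $W$ as in (a). The field $-KB_1|_{z=0}$ also has zero flux, and we let $W_1$ be its linear extension from Lemma \ref{Lext}. Finally, put
\[
U_b=\eps^{-1}(B_0+\eps KB_0)^\eps+(B_1+\eps KB_1)^\eps .
\]
On $\Sigma$, the coefficients of $\eps^{-1}$, $1$ and $\eps$ in $U$ are $\zeta$, $\bar\xi$ and $0$. Hence $U=\xi$ there. Properties (a) and (b) are clear.

\emph{The residual.} We have
\begin{align*}
\mathcal N(U_o)={}&\nabla\big(\eps^{-3}\pt(\phi_0+\eps\phi_1)+\tfrac12|U_o-\xi|^2\big)+\eps^{-1}\pt W_1\\
&+\curl(W+\eps W_1)\times(U_o-\xi)-\Delta(W+\eps W_1).
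\end{align*}
Apart from the gradient, this is $-\eps^{-1}f^0-f^1$ plus a term $O(\eps)$ of bounded support. Next,
\[
\mathcal N(U)-\mathcal N(U_o)=(\eps^{-2}\pt-\Delta)U_b+(U-\xi)\cdot\nabla U_b+U_b\cdot\nabla U_o .
\]
We compute modulo terms $O(\eps^{-1}e^{-d/4\eps})$, and write $\equiv$ accordingly. We may assume $d<d_0$. Replacing $x$ by $\sigma(x)$ in a smooth coefficient produces an error $O(\eps z)$. Since $\pt-\pz^2$ annihilates $B_0$ and $KB_0$,
\[
(\eps^{-2}\pt-\Delta)U_b\equiv\eps^{-2}\big[(\pt-\pz^2)B_1-\Delta d\,\pz B_0\big]^\eps .
\]
On $\Sigma$ we have $h\cdot n=0$, $\partial_n(h\cdot n)=-\Div_\Sigma a$ and $(W-\bar\xi)\cdot n=0$. Together with the choice of $\phi_1$, this gives $(U-\xi)\cdot n=N+O(\eps(1+z)^2)$. Hence
\[
(U-\xi)\cdot\nabla U_b+U_b\cdot\nabla U_o\equiv\eps^{-2}\big[S\cdot\nabla B_0+N\pz B_0+B_0\cdot\nabla a\big]^\eps .
\]
Adding the last two relations, we obtain
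\[
\mathcal N(U)-\mathcal N(U_o)\equiv\eps^{-2}[(G\cdot n)n]^\eps\equiv-\eps^{-1}\nabla[\mathcal I(G\cdot n)]^\eps .
\]
This proves (c).
\end{proof}

Since $\overline{f^0}=0$ and $f^0,f^1=O(|x|^{-5})$, the lemma implies
\begin{gather}
|U-\xi|+d\,|\nabla U|\le C\eps^{-1},\qquad|\bar U|\le C(1+|x|)^{-4},\label{Ub}\\
\|f_\eps\|_*+\eps\|f_\eps\|_{L^\infty(L^2)}\le C,\qquad\|r_\eps\|_*+\int_{d<\sqrt\eps}e'_\eps(f_\eps)\le C\eps^{1/2}.\label{fb}
\end{gather}

\section{On the Uniform Solvability of the Linear Problem}
From now on we assume (N). Let $\mu\in[0,1]$, and let $v\in L^\infty(\Omega\times\T)$ be solenoidal. We study the problem
\begin{equation}\label{lin}
\begin{gathered}
\eps^{-2}\pt w+\mu w-\Delta w+(U-\xi+v)\cdot\nabla w+w\cdot\nabla U+\nabla q=f-\Div F,\\
\Div w=0,\qquad w|_\Sigma=0,
\end{gathered}
\end{equation}
where $\|(f,F)\|_*<\infty$. The damping $\mu$ is auxiliary. We call $w$ an \emph{admissible solution} if $w\in L^2(\DD)$, both $\pt w$ and $\mu w$ belong to $L^2(L^2)$, the weak form of \eqref{lin} holds for test functions in $L^2(\mathcal V)$, and
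\begin{equation}\label{en}
\|\nabla w\|^2+\la w\cdot\nabla U,w\ra\le\ell(w).
\end{equation}
If $\eps\|v\|_{L^\infty}\le1$, then \eqref{Ub} and Lemma \ref{Lineq} give, for almost every $\tau$,
\begin{equation}\label{conv}
\|(U-\xi+v)\cdot\nabla w+w\cdot\nabla U\|_2\le C\eps^{-1}\|\nabla w\|_2 .
\end{equation}

We start with a Liouville theorem. Let $\rho(s)=(1+s)^{-3}$.

\begin{lemma}\label{LLiou}
Fix $\sigma\in\Sigma$, take Cartesian coordinates $y=(y',z)$ with $n(\sigma)=e_3$, and write $S=S(\sigma,z,\tau)$. Let $w$ be a solenoidal field on $\R^3_+\times\T$ that vanishes at $z=0$ and satisfies
\begin{gather}
\int_{\R^3_+}\rho(|y'|)\Big(\overline{|\nabla w|^2}+\sum_m|m|\,|\hat w_m|^2\Big)dy<\infty,\label{wt}\\
\pt w-\Delta w+S\cdot\nabla w+w_3\,\pz S+\nabla q=0\label{half}
\end{gather}
in the sense of distributions. Then $w=0$.
\end{lemma}
\begin{proof}
\emph{Step 1: the symbol is invertible for $k\neq0$.} Consider the complex spaces
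\[
\mathcal X=L^2(\T;W_0^{1,2}(0,\infty))\cap H^{1/2}(\T;L^2(0,\infty)),\qquad
\mathcal Z=\{(\gamma_1,\gamma_2):\gamma_1,\pz\gamma_1,\gamma_2\in\mathcal X\}.
\]
Smooth functions with compact support in $(0,\infty)\times\T$ are dense in $\mathcal Z$. For $k\in\R^2\setminus\{0\}$, the map
\[
T_k\gamma=(ik\,\pz\gamma_1+ik^\perp\gamma_2,\ |k|^2\gamma_1)
\]
is an isomorphism of $\mathcal Z$ onto $\mathcal X_k=\{\psi=(\psi',\psi_3)\in\mathcal X^3:ik\cdot\psi'+\pz\psi_3=0\}$. Using the Hermitian product on $(0,\infty)\times\T$, put
\[
b_k(\psi,\varphi)=\la\pt\psi,\varphi\ra+\la\pz\psi,\pz\varphi\ra+\la(|k|^2+ik\cdot S)\psi,\varphi\ra+\la\psi_3\pz S,\varphi\ra .
\]
The form $b_k(T_k\cdot,T_k\cdot)$ defines an operator $\mathsf M(k)$ from $\mathcal Z$ to its antidual, which is a polynomial in $k$.

Let $b_k^0$ be $b_k$ without its last term. By \eqref{Hil} and Young's inequality,
\[
\re b_k^0(\psi,\psi+\kappa\mathcal H\psi)\ge c_k\|\psi\|_{\mathcal X}^2
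\]
if $\kappa>0$ is small. By the Lax--Milgram theorem, $b_k^0$ is invertible on $\mathcal X_k$. The last term of $b_k$ is compact, by \eqref{cpt} and the decay of $\pz S$. So $\mathsf M(k)$ is Fredholm of index zero.

Suppose that $b_k(\psi,\cdot)=0$ on $\mathcal X_k$. Testing with $T_k(\gamma_1,0)$ shows that $\psi_3$ solves \eqref{OS}. Hence $\psi_3=0$ by (N). Then $b_k^0(\psi,\cdot)=0$, and so $\psi=0$. Thus $\mathsf M(k)^{-1}$ exists and is smooth for $k\ne0$.

\emph{Step 2: the tangential spectrum of $w$ is contained in $\{0\}$.} Let $\mathcal F$ and $*$ denote the Fourier transform and convolution in $y'$. Take $\eta$ with $\mathcal F\eta\in C_0^\infty(\R^2\setminus\{0\})$. Since $\eta$ is the divergence of a Schwartz field, \eqref{wt} controls the $L^2$ norm in $(z,\tau)$ of $\eta*w$, including its time average. It also controls the other parts of the $\mathcal X$ norm. So $y'\mapsto(\eta*w)(y',\cdot,\cdot)$ is a smooth $\mathcal X^3$-valued function of polynomial growth.

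Put $\gamma=(\eta*w_3,\,-\nabla'^\perp\cdot(\eta*w'))$. Because $\pz w_3=-\nabla'\cdot w'$, this function is $\mathcal Z$-valued and of polynomial growth, and
\[
T_{-i\nabla'}\gamma=-\Delta'\eta*w .
\]
The right-hand side solves \eqref{half}, whose coefficients do not depend on $y'$. We test with the solenoidal fields $T_{-i\nabla'}\tilde\gamma$, where $\tilde\gamma\in C_0^\infty(\R^3_+\times\T)$, and obtain $\mathsf M(-i\nabla')\gamma=0$. Thus $\mathsf M(k)\mathcal F\gamma=0$. Here $\mathcal F\gamma$ is a $\mathcal Z$-valued distribution with compact support in $\{k\ne0\}$. Step 1 gives $\gamma=0$, and hence $\eta*w=0$.

\emph{Step 3: the zero mode.} For $\psi\in C_0^\infty((0,\infty)\times\T)$, the function $y'\mapsto\la w(y'),\psi\ra$ belongs to $L^2(\rho\,dy')$, because $w$ vanishes at $z=0$. By Step 2 it is a polynomial. The only polynomials in this space are the constants, so $w=w(z,\tau)$. Being solenoidal with zero trace, it has $w_3=0$.

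The curl of \eqref{half} now shows that $im\hat w_m-\pz^2\hat w_m$ is constant for each $m$. If $m\ne0$, then $\hat w_m\in W_0^{1,2}(0,\infty)$ by \eqref{wt}. So the constant is zero, and $\hat w_m=0$. If $m=0$, then $\pz\bar w$ is affine and square integrable, so $\bar w=0$.
\end{proof}

The next two lemmas concern a sequence of admissible solutions $w_j$, with parameters $\eps_j,\mu_j,v_j$ and data $f_j,F_j,\ell_j$, such that
\begin{equation}\label{seq}
\eps_j\to0,\qquad\eps_j\|v_j\|_{L^\infty}\to0,\qquad\sup_j\|w_j\|_E<\infty .
\end{equation}
We often write $\eps$ for $\eps_j$. The first lemma shows that the boundary layer produces no energy in the limit.

\begin{lemma}\label{Llayer}
Assume \eqref{seq} and $\int_{d<\sqrt\eps}e'_\eps(f_j,F_j)\to0$. Then $\la w_j\cdot\nabla U_b,w_j\ra\to0$.
\end{lemma}
\begin{proof}
By Lemma \ref{Lapp}(b), for each $L\ge4$,
\[
|\la w_j\cdot\nabla U_b,w_j\ra|\le C\eps^{-2}\int_{d<L\eps}\overline{|w_j|^2}+CL^2e^{-L/2}\|w_j/d\|^2 .
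\]
Since $\|w_j/d\|$ is bounded, it suffices to show that the first term tends to zero for fixed $L$. Suppose that it stays above a positive number along a subsequence. Let $\eta_j=\eps+\int_{d<\sqrt\eps}e'_\eps(f_j,F_j)$, so that $\eta_j\to0$. For $\sigma\in\Sigma$ put
\begin{align*}
m_j(\sigma)&=\eps^{-2}\int_{\Omega\cap\{|x-\sigma|<2L\eps\}}\overline{|w_j|^2}\,dx,\\
M_j(\sigma)&=\int_{d<\sqrt\eps}\rho\Big(\frac{|\sigma(x)-\sigma|}{\eps}\Big)\big[e_\eps(w_j)+\eta_j^{-1}e'_\eps(f_j,F_j)\big]dx .
\end{align*}
By Fubini's theorem, $\int_\Sigma m_j\ge c\eps^2$ and $\int_\Sigma M_j\le C\eps^2$. Hence there are a number $\Lambda$, independent of $j$, and points $\sigma_j$ with $M_j(\sigma_j)<\Lambda m_j(\sigma_j)$.

Choose rotations $O_j$ with $O_je_3=n(\sigma_j)$. Along a subsequence, $\sigma_j\to\sigma$ and $O_j$ converges. We extend $w_j$ by zero and define
\[
\tilde w_j(y,\tau)=c_jO_j^{T}w_j(x,\tau),\qquad x=\sigma_j+\eps O_jy,\qquad c_j^2=\eps/m_j(\sigma_j).
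\]
We define $\tilde f_j$ and $\tilde F_j$ in the same way, with the factors $c_j\eps^2$ and $c_j\eps$. The rescaled domains converge to $\R^3_+$, and $d(x)/\eps\to y_3$ and $|\sigma(x)-\sigma_j|/\eps\to|y'|$ locally uniformly. A change of variables gives
\[
\int_{|y|<2L}\overline{|\tilde w_j|^2}\,dy=1,\qquad
\int_{d<\sqrt\eps}\rho\Big(\frac{|\sigma(x)-\sigma_j|}{\eps}\Big)\,e_1(\tilde w_j)\,dy\le\Lambda ,
\]
where $e_1$ is the density $e_\eps$ with $\eps=1$. Likewise, the squared $L^2$ norms of $\tilde f_j$ and $\tilde F_j$ are $O(\eta_j)$ on each compact subset of $\R^3_+\times\T$.

By Poincar\'e's inequality and \eqref{cpt}, a subsequence of $\tilde w_j$ converges in $L^2_{\rm loc}(\R^3\times\T)$, and its gradients converge weakly there. The limit $\tilde w$ is nonzero and solenoidal, vanishes for $y_3<0$, and satisfies \eqref{wt}. In the rescaled equation the damping is $\eps^2\mu_j$, and the coefficient $\eps v_j$ tends to zero uniformly. Moreover, $\eps(U-\xi)$ converges to $S(\sigma,y_3,\tau)$ locally uniformly, together with its first $y$-derivatives. So $\tilde w$ solves \eqref{half}. This contradicts Lemma \ref{LLiou}.
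\end{proof}

The second lemma describes what happens outside the layer.

\begin{lemma}\label{Lout}
Assume \eqref{seq}. Let $\mathsf f\in L^2(L^2)$ have zero average, and suppose that $\eps\ell_j(\varphi)\to\la\mathsf f,\varphi\ra$ for all solenoidal $\varphi\in C_0^\infty(\Omega\times\T)$. Then there is a time-independent $g\in\DD$ such that, along a subsequence,
\[
w_j\rightharpoonup g\ \text{ in }L^2(\DD),\qquad\eps^{-1}w_j^\sharp\rightharpoonup Y:=Y_g+PJ\mathsf f\ \text{ in }L^2(L^2),
\]
and $(1+|x|)^{-2}(w_j-g)\to0$ in $L^2(L^2)$. Moreover, for $\varphi\in\mathcal D$,
\begin{align}
\la(U-\xi)\cdot\nabla w_j+w_j\cdot\nabla U,\varphi\ra&\to((W-\bar\xi)\cdot\nabla g+g\cdot\nabla W,\varphi)+\la Y,[\varphi,h]\ra,\label{o1}\\
\la w_j\cdot\nabla U_o,w_j\ra&\to(g\cdot\nabla W,g)+\la Y,[g,h]\ra+\la\mathsf f,Y\ra.\label{o2}
\end{align}
\end{lemma}
\begin{proof}
Since $\|w_j^\sharp\|\le C\eps$, the weak limits $g$ and $Y$ exist along a subsequence, $g$ is independent of $\tau$, $\bar Y=0$ and $PY=Y$. The weighted convergence follows from Rellich's theorem and Hardy's inequality.

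Multiply \eqref{lin} by $\eps$ and pass to the limit with compactly supported test functions. The term $U_b$ is exponentially small on their support, and we get
\begin{equation}\label{Yeq}
\pt Y+P(h\cdot\nabla g+g\cdot\nabla h)=P\mathsf f .
\end{equation}
As $h\cdot\nabla g+g\cdot\nabla h=\curl g\times h+\nabla(g\cdot h)$, this gives the formula for $Y$.

Recall that $U_o-\xi=\eps^{-1}h+\nabla\phi_1+W-\bar\xi+\eps W_1$. In \eqref{o1} and \eqref{o2} the terms containing $\phi_1$ tend to zero, because $\bar\phi_1=0$. The limits of the terms containing $W-\bar\xi$ and $\eps W_1$ are clear. Since $\nabla h$ is symmetric and $\bar h=0$,
\[
\eps^{-1}\la h\cdot\nabla w_j+w_j\cdot\nabla h,\varphi\ra=\la\eps^{-1}w_j^\sharp,[\varphi,h]\ra ,
\]
which proves \eqref{o1}. For the same reasons,
\[
\eps^{-1}\la w_j\cdot\nabla h,w_j\ra=2\la\bar w_j\cdot\nabla h,\eps^{-1}w_j^\sharp\ra+O(\eps)\to2\la g\cdot\nabla h,Y\ra .
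\]
Pairing \eqref{Yeq} with $Y$ gives $\la h\cdot\nabla g+g\cdot\nabla h,Y\ra=\la\mathsf f,Y\ra$. Hence $2\la g\cdot\nabla h,Y\ra=\la[g,h],Y\ra+\la\mathsf f,Y\ra$, and \eqref{o2} follows.
\end{proof}

We can now prove the main result of this section.

\begin{proposition}\label{P}
There are $\eps_1,\delta_1\in(0,1]$ and $C>0$ with the following properties. Let $\eps\le\eps_1$, $\mu\in[0,1]$ and $\|v\|_{L^\infty}\le\delta_1/\eps$. Then every admissible solution of \eqref{lin} satisfies
\begin{equation}\label{est1}
\|w\|_E\le C\|(f,F)\|_* .
\end{equation}
If $F=0$ and $f\in L^\infty(L^2)$, it also satisfies
\begin{equation}\label{est2}
\|\nabla w\|_{L^\infty(L^2)}+\eps^{1/2}\|w\|_{L^\infty}+\eps^{-1}\|\pt w\|+\eps\|D^2w\|\le C\big(\|f\|_*+\eps\|f\|_{L^\infty(L^2)}\big).
\end{equation}
For such data and $\mu>0$, there is exactly one admissible solution.
\end{proposition}
\begin{proof}
\emph{Proof of \eqref{est1}.} Test \eqref{lin} with $\mathcal Hw\in L^2(\mathcal V)$. By \eqref{Hil}, \eqref{dual} and \eqref{conv},
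\[
\eps^{-2}\sum_m|m|\|\hat w_m\|_2^2\le C\eps^{-1}\|\nabla w\|\,\|w^\sharp\|+C\|(f,F)\|_*\|w\|_E .
\]
Hence
\begin{equation}\label{half2}
\|w\|_E\le C\big(\|\nabla w\|+\|(f,F)\|_*\big).
\end{equation}
Suppose that \eqref{est1} fails for every choice of the constants. Then there is a sequence satisfying \eqref{seq} with $\|w_j\|_E=1$ and $\|(f_j,F_j)\|_*\to0$. Lemma \ref{Llayer} applies. Lemma \ref{Lout} applies with $\mathsf f=0$, because $\eps\|\varphi\|_E$ is bounded for a fixed test function. These two lemmas and Lemma \ref{Ldrift} give
\[
\la w_j\cdot\nabla U,w_j\ra\to(g\cdot\nabla W,g)+\la Y_g,[g,h]\ra=(g\cdot\nabla(W+V_S),g).
\]
But $W+V_S$ is a Hopf extension. So \eqref{en} yields
\[
\limsup\|\nabla w_j\|^2\le\tfrac12\|\nabla g\|_2^2\le\tfrac12\liminf\|\nabla w_j\|^2 .
\]
Thus $\|\nabla w_j\|\to0$, which contradicts \eqref{half2}.

\emph{Proof of \eqref{est2}.} Let $M=\|f\|_*+\eps\|f\|_{L^\infty(L^2)}$ and $G=f-(U-\xi+v)\cdot\nabla w-w\cdot\nabla U$. By \eqref{conv} and \eqref{est1}, $\|G\|\le CM/\eps$. The average satisfies $\mu\bar w-\Delta\bar w+\nabla\bar q=\bar G$, so that $\mu\|\bar w\|_2\le\|\bar G\|_2$. Lemma \ref{Lineq} gives $\|D^2\bar w\|_2\le CM/\eps$ and $\|\bar w\|_\infty\le CM\eps^{-1/2}$.

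For $m\ne0$ we have $(im\eps^{-2}+\mu+\mathcal A)\hat w_m=P\hat G_m$. Therefore
\[
\eps^{-2}\|\pt w\|+\|\mathcal Aw^\sharp\|\le2\|G\|\le CM/\eps,
\]
and consequently
\[
\sup_\tau\|\nabla w^\sharp\|_2^2\le C\big(\|\nabla w^\sharp\|^2+\|\pt w\|\,\|\mathcal Aw^\sharp\|\big)\le CM^2 .
\]
Using \eqref{conv} again, we get $\|G\|_{L^\infty(L^2)}\le CM/\eps$. For $t\le1$, Lemma \ref{Lineq} and the spectral theorem bound $\|e^{-t\mathcal A}\psi\|_\infty$ both by $Ct^{-3/4}\|\psi\|_2$ and by $Ct^{-1/4}\|\mathcal A^{1/2}\psi\|_2$. Duhamel's formula on $[\tau-1,\tau]$ then gives
\[
\|w^\sharp(\tau)\|_\infty\le C\eps^{-1/2}M+C\eps^2\int_0^1(\eps^2s)^{-3/4}\,\frac M\eps\,ds\le CM\eps^{-1/2}.
\]
Together with Lemma \ref{Lineq}, this proves \eqref{est2}.

\emph{Existence and uniqueness.} Let $\mu>0$. Consider the bilinear form of \eqref{lin} on $L^2(\mathcal V)\cap H^{1/2}(\T;L^2)$. The transport term is bounded and skew-symmetric. Without the term $w\cdot\nabla U$, the form is therefore invertible, by testing with $w+\kappa\mathcal Hw$ as in Lemma \ref{LLiou}. The omitted term is compact, by \eqref{cpt} and the decay of $\nabla U$. So Fredholm's alternative holds.

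A solution in this space has $G\in L^2(L^2)$, and hence $\pt w\in L^2(L^2)$. It satisfies \eqref{en}, as is seen by testing with $w$. So the solutions in this space are exactly the admissible ones. By \eqref{est1} the kernel is trivial, and the proof is complete.
\end{proof}

\section{On the Nonlinear Problem and Its Streaming Limit}
A \emph{regular solution} of \eqref{NS} is a solution $(u,p)\in C^\infty(\overline\Omega\times\T)$ such that
\begin{equation}\label{class}
u\in L^\infty(L^6\cap L^\infty),\qquad\pt u,\ \nabla u,\ D^2u\in L^2(L^2),
\end{equation}
and whose mean dissipation does not exceed the mean power supplied by the body:
\begin{equation}\label{EI}
\|\nabla u\|^2+\overline{\xi\cdot\int_\Sigma(\partial_nu-pn)}\le0 .
\end{equation}
A \emph{weak solution} of \eqref{lim} is a solenoidal field $V\in L^6$, with $\nabla V\in L^2$ and trace $\bar\xi+V_R$, such that
\begin{equation}\label{weak}
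(\nabla V,\nabla\varphi)+((V-\bar\xi)\cdot\nabla V+\curl V\times V_S,\varphi)=0\qquad\text{for all }\varphi\in\mathcal D .
\end{equation}

\begin{lemma}\label{Lequiv}
Let $(u,p)$ be a smooth solution of \eqref{NS} in the class \eqref{class}. Then \eqref{EI} holds if and only if $w=u-U$ is an admissible solution of \eqref{lin} with $\mu=0$, $v=w$, $f=f_\eps$ and $F=0$.
\end{lemma}
\begin{proof}
The equation for $w$ follows from Lemma \ref{Lapp}(c), and $w$ lies in the required spaces. Test \eqref{NS} with $U$, and test $\mathcal N(U)+\nabla\Pi=-f_\eps$ with $w$. The integrations by parts are justified, because $\nabla p\in L^2(L^2)$, the field $U$ has zero flux, and $U$, its derivatives and $\nabla\Pi$ are $O(|x|^{-3})$. The first test shows that the left-hand side of \eqref{EI} equals
\[
\la\nabla u,\nabla w\ra+\la\eps^{-2}\pt U+(u-\xi)\cdot\nabla U,w\ra .
\]
The second shows that this expression equals $\|\nabla w\|^2+\la w\cdot\nabla U,w\ra-\la f_\eps,w\ra$.
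\end{proof}

Here is the main result. Recall that $U^0$ is the explicit field \eqref{U0}, of size $\eps^{-1}$, and that (N) was verified in Lemma \ref{LN} and Remark \ref{Rline}.

\begin{theorem}\label{T1}
Let $\bar\xi\in\R^3$ be arbitrary, and let $\zeta\in C^\infty(\T;\R^3)$ have zero average and satisfy {\rm(N)}. There are positive constants $\eps_0,\delta,C$, depending only on $\Omega,\bar\xi,\zeta$, for which the following holds. Call a regular solution of \eqref{NS} \emph{laminar} if $\|u-U^0\|_{L^\infty}\le\delta/\eps$.
\begin{itemize}
\item[\rm(i)] For every $\eps\le\eps_0$ there is at least one laminar solution.
\item[\rm(ii)] For $\eps\le\eps_0$, every laminar solution satisfies
\[
\|u-U^0\|_{L^\infty}\le C\eps^{-1/2},\quad\|\nabla(u-U)\|_{L^\infty(L^2)}\le C,\quad\|(u-U)^\sharp\|_{L^\infty(L^2)}\le C\eps .
\]
\item[\rm(iii)] Let $u_j$ be any laminar solutions with $\eps_j\to0$. Then there is a weak solution $V$ of \eqref{lim} such that, along a subsequence, $\bar u_j\to V$ weakly in $L^6(\Omega)$ and strongly in $L^q(\Omega_R)$, and $\nabla\bar u_j\rightharpoonup\nabla V$ in $L^2(\{d>r\})$, for all $q<6$ and $R,r>0$.
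\end{itemize}
\end{theorem}
\begin{proof}
We take $\delta=\delta_1/2$, and we decrease $\eps_0\le\eps_1$ as needed.

\emph{Step 1: proof of} (ii). If $u$ is laminar, then $w=u-U$ satisfies $\|w\|_{L^\infty}\le\delta/\eps+C\le\delta_1/\eps$. Lemma \ref{Lequiv}, Proposition \ref{P} and \eqref{fb} give
\begin{equation}\label{wb}
\|w\|_E+\|\nabla w\|_{L^\infty(L^2)}+\eps^{1/2}\|w\|_{L^\infty}+\eps^{-1}\|\pt w\|+\eps\|D^2w\|\le C .
\end{equation}
This implies (ii).

\emph{Step 2: a fixed point.} Fix $\eps\le\eps_0$ and $\mu\in(0,1]$. Let $\mathcal K$ be the set of solenoidal $v$ with $\|v\|_{L^\infty}\le\delta_1/\eps$. It is convex, and it is compact and metrizable in the weak-$*$ topology. For $v\in\mathcal K$, let $\mathcal Tv$ be the admissible solution of \eqref{lin} with $f=f_\eps$ and $F=0$. It satisfies \eqref{wb}. Hence $\mathcal T$ maps $\mathcal K$ into itself if $\eps_0$ is small.

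Let $v_i\to v$ weakly-$*$ in $\mathcal K$. The fields $\mathcal Tv_i$ satisfy \eqref{wb}, and they are bounded in $L^2(L^2)$ because $\mu>0$. By \eqref{cpt} they are relatively compact in $L^2_{\rm loc}$. So we can pass to the limit in $\Div(v_i\otimes\mathcal Tv_i)$. By uniqueness, every limit point equals $\mathcal Tv$. Thus $\mathcal T$ is continuous, and the Schauder--Tychonoff theorem gives a fixed point $w_\mu$.

The bound \eqref{wb} is uniform in $\mu$. Along a sequence $\mu\to0$, the fields $w_\mu$ converge weakly in the norms of \eqref{wb}, and strongly in $L^2$ with the weight $(1+|x|)^{-4}$. The limit $w$ satisfies \eqref{wb} and solves \eqref{lin} with $\mu=0$ and $v=w$. It satisfies \eqref{en} by lower semicontinuity.

\emph{Step 3: smoothness.} In this step constants may depend on $\eps$. Let $\mathscr W$ be the space of fields in $L^2(\DD)$ with $\pt w,D^2w\in L^2(L^2)$. It is embedded in $L^\infty(\DD)\cap L^2(L^\infty)$. So $(w^1,w^2)\mapsto w^1\cdot\nabla w^2$ is bounded from $\mathscr W\times\mathscr W$ to $L^2(L^2)$.

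Suppose that $\pt^iw\in\mathscr W$ for $i\le l$, which is true for $l=0$. The difference quotients $\theta$ of $\pt^lw$ in time have zero average and are bounded in $L^2(L^2)$. They solve a periodic Stokes system. Since $w\in L^\infty$ and $\nabla w\in L^\infty(L^2)$, its right-hand side is bounded in $L^2(L^2)$ by
\[
C\big(1+\|\nabla\theta\|+\|\theta\|_{L^2(L^\infty)}\big)\le C_\eta+\eta\|D^2\theta\|\qquad\text{for every }\eta>0 .
\]
The Fourier series estimate in the proof of \eqref{est2} then bounds $\theta$ in $\mathscr W$. Hence $\pt^{l+1}w\in\mathscr W$. So all time derivatives of $w$ belong to $\mathscr W$. Regularity for the steady Stokes system \cite[Chapter IV]{Gb}, applied repeatedly, shows that $w$ and its pressure are smooth on $\overline\Omega\times\T$. Also $w\in C(\T;W^{1,6})$, so $w\to0$ uniformly at infinity.

By Lemma \ref{Lequiv}, $u=U+w$ is a regular solution. By \eqref{wb} it is laminar if $\eps_0$ is small. This proves (i).

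\emph{Step 4: proof of} (iii). By \eqref{wb}, the fields $w_j=u_j-U$ satisfy \eqref{seq} with $v_j=w_j$. We apply Lemma \ref{Lout} with $\mathsf f=f^0$ and put $V=W+g$. Since $\bar u_j=W+\bar w_j+\eps\bar W_1+\bar U_b$, the stated convergences hold, and $V=\bar\xi+V_R$ on $\Sigma$.

By the definition of $f^0$, we have $Y=Y_V-PW_1^\sharp$. Moreover, $\la PW_1^\sharp,[\varphi,h]\ra=\la\curl W_1\times h,\varphi\ra$. Lemma \ref{Ldrift} and the definition of $f^1$ therefore give, for all $\varphi\in\DD$,
\begin{equation}\label{id}
\la Y,[\varphi,h]\ra-\la f^1,\varphi\ra=(\nabla W,\nabla\varphi)+((W-\bar\xi)\cdot\nabla W+\curl V\times V_S,\varphi).
\end{equation}
Now test \eqref{lin} with a time-independent $\varphi\in\mathcal D$. The terms with $\pt w_j$ and $f^0$ vanish. Using \eqref{o1} and the strong local convergence of $w_j$, we obtain
\[
(\nabla g,\nabla\varphi)+((V-\bar\xi)\cdot\nabla g+g\cdot\nabla W,\varphi)+\la Y,[\varphi,h]\ra=\la f^1,\varphi\ra .
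\]
By \eqref{id}, this is \eqref{weak}.
\end{proof}

By Remark \ref{Rline}(iii), $V$ is never zero when $\bar\xi=0$ and the oscillation is along a line. Thus every such body generates a mean flow of order one, although $\bar u_j$ vanishes on its surface.

We finally consider a body with a net motion. A weak solution $V\in L^4$ of \eqref{lim} is \emph{non-degenerate} if $\theta=0$ is the only field in $\DD\cap L^4$ with
\begin{equation}\label{ND}
(\nabla\theta,\nabla\varphi)+((V-\bar\xi)\cdot\nabla\theta+\theta\cdot\nabla V+\curl\theta\times V_S,\varphi)=0\qquad\text{for all }\varphi\in\mathcal D .
\end{equation}

\begin{theorem}\label{T2}
Under the assumptions of Theorem \ref{T1}, let $\bar\xi=\lambda e_1$ with $\lambda>0$.
\begin{itemize}
\item[\rm(i)] Every regular solution has the wake decay \eqref{wake}, with a bound that may depend on the solution and on $\eps$.
\item[\rm(ii)] In Theorem \ref{T1}{\rm(iii)}, $\bar u_j\to V$ strongly in $L^4(\Omega)\cap L^6(\Omega)$, and $\nabla(u_j-U)\to\nabla(V-W)$ strongly in $L^2(L^2)$.
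\item[\rm(iii)] Let $u_j^1,u_j^2$ be laminar solutions for the same $\eps_j\to0$. If their averages converge to the same non-degenerate $V$, then $u_j^1=u_j^2$ for all large $j$.
\item[\rm(iv)] There is $c=c(\Omega)>0$ such that, if $\lambda+\overline{|\zeta|^2}\le c\lambda^{1/2}$, there is exactly one laminar velocity field for each sufficiently small $\eps$.
\end{itemize}
\end{theorem}
\begin{proof}
(i) We use the change of variables of \cite{G2}. For large $|x|$, the field $u(x-\eps J\zeta(\tau),\tau)$ solves the Navier--Stokes equations with the constant drift $\lambda e_1$. We cut it off near the body. Since its flux is zero, Bogovskii's operator \cite[Section III.3]{Gb} restores the divergence condition by a smooth correction of compact support. The result is a smooth periodic solution in $\R^3$ whose force is smooth and compactly supported. By \eqref{class}, its oscillating part belongs to $L^\infty(L^2\cap L^\infty)$. Lemma \ref{LE} applies.

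(ii) We first record an estimate for any admissible solution of \eqref{lin} with $\mu=0$. Put $b=U-\eps^{-1}\zeta$. For $\varphi\in\mathcal D$,
\[
\lambda(\partial_1\bar w,\varphi)=(\nabla\bar w,\nabla\varphi)-\la b\otimes w+w\otimes b+v\otimes w,\nabla\varphi\ra-\ell(\varphi).
\]
Now $\overline{b\otimes w}=\bar U\otimes\bar w+\overline{b^\sharp\otimes w^\sharp}$, and by \eqref{Ub} its $L^2$ norm is at most $C\|w\|_E$. Hence
\begin{equation}\label{d1}
\lambda|\partial_1\bar w|_{-1}\le C\big(\|w\|_E+\|(f,F)\|_*\big)+\|v\|_{L^\infty(L^4)}\|w\|_{L^2(L^4)} .
\end{equation}
By interpolation between $L^2$ and $L^6$, we also have $\|w^\sharp\|_{L^2(L^4)}\le C\eps^{1/4}\|w\|_E$.

Let $w_j$ and $g$ be as in Step 4 above. By (i), $\bar w_j\in L^4$. By Theorem \ref{T1}(ii), $\|w_j^\sharp\|_{L^\infty(L^4)}\le C\eps^{1/4}$. So \eqref{d1} and Lemma \ref{LX} give
\[
\|\bar w_j\|_4^4\le C(1+|\partial_1\bar w_j|_{-1})\le C(1+\|\bar w_j\|_4^2).
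\]
Thus $\|\bar w_j\|_4$ and $|\partial_1\bar w_j|_{-1}$ are bounded. In particular, $g\in L^4$ and $|\partial_1g|_{-1}<\infty$.

We pass to the limit in \eqref{en}. Lemma \ref{Llayer} applies because of \eqref{fb}, and $\la f_\eps,w_j\ra\to\la f^0,Y\ra+\la f^1,g\ra$. With \eqref{o2} and \eqref{id} we obtain
\begin{equation}\label{ls}
\limsup\|\nabla w_j\|^2\le-(\nabla W,\nabla g)-((V-\bar\xi)\cdot\nabla W+\curl V\times V_S,g).
\end{equation}
On the other hand, after writing $(V\cdot\nabla g,\varphi)=-(V\cdot\nabla\varphi,g)$, we may let $\varphi\to g$ in \eqref{weak}. The term with $\partial_1g$ vanishes by Lemma \ref{LX}. The term $(V\cdot\nabla g,g)$ vanishes too, because a cut-off at radius $R$ leaves an error of at most $C\|V\|_4\|g\|_4\|g/d\|_{L^2(|x|>R)}$. So the right-hand side of \eqref{ls} equals $\|\nabla g\|_2^2$.

It follows that $\nabla w_j\to\nabla g$ strongly. Lemma \ref{LX}, applied to $\bar w_j-g$, then gives
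\begin{equation}\label{L4}
w_j\to g\quad\text{in }L^\infty(L^4).
\end{equation}
Since $\bar U\to W$ in $L^4\cap L^6$, assertion (ii) follows.

(iii) Let $w_j^i=u_j^i-U$, and suppose that $w_j^1\ne w_j^2$ along a subsequence. Put
\[
\theta_j=(w_j^1-w_j^2)/\|w_j^1-w_j^2\|_E .
\]
This field solves \eqref{lin} with $\mu=0$, $v=w_j^2$, $f=0$ and $F_j=\theta_j\otimes w_j^1$, so that $\ell_j(\varphi)=\la\theta_j\cdot\nabla\varphi,w_j^1\ra$.

We check that $\theta_j$ is admissible. For fixed $j$, part (i) bounds its $L^2$ norm on $\{R<|x|<2R\}$ uniformly in $R$ and $\tau$. So its $L^{6/5}$ norm there is $O(R)$. Since $\nabla q\in L^2(L^2)$, we may normalize the pressure so that $q\in L^2(L^6)$. Test the equation with $\theta_j$ times a standard cut-off at radius $R$. The errors are at most $C/R+C\|q\|_{L^2(L^6(|x|>R))}$, which tends to zero. Hence \eqref{en} holds with equality.

By \eqref{d1}, \eqref{L4} and Lemma \ref{LX}, we have $\|\bar\theta_j\|_4^4\le C(1+\|\bar\theta_j\|_4)$. So $\theta_j$ is bounded in $L^2(L^4)$, and $F_j$ is bounded in $L^2(L^2)$. Lemma \ref{Lout} applies with $\mathsf f=0$ and gives a limit $\theta\in\DD\cap L^4$. By \eqref{o1}, \eqref{L4} and Lemma \ref{Ldrift}, $\theta$ solves \eqref{ND}. Hence $\theta=0$.

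Therefore $\theta_j\to0$ in $L^2(L^4(\Omega_R))$ for every $R$. As $g\in L^4$,
\[
\|F_j\|\le\|\theta_j\|_{L^2(L^4)}\|w_j^1-g\|_{L^\infty(L^4)}+\|\theta_j\otimes g\|\to0 .
\]
Now \eqref{est1} gives $\|\theta_j\|_E\to0$, a contradiction.

(iv) By (ii), (iii) and Theorem \ref{T1}, it suffices to show that \eqref{lim} has at most one weak solution in $L^4$, and that this solution is non-degenerate. In the rest of the proof, constants depend only on $\Omega$. Let $s=\lambda+\overline{|\zeta|^2}\le c\lambda^{1/2}$. Then $\lambda\le s\le c^2$.

By \eqref{VR}, $|V_S|\le Cs(1+|x|)^{-4}$, and the linear extension $Z$ of $\bar\xi+V_R$ satisfies $\|Z\|_{C^1}\le Cs$. Let $V=Z+\tilde g\in L^4$ be a weak solution. The equation shows that $|\partial_1\tilde g|_{-1}<\infty$, so we may test with $\tilde g$ as in (ii). For small $c$ we obtain
\[
\|\nabla\tilde g\|_2\le Cs,\qquad\lambda|\partial_1\tilde g|_{-1}\le Cs+\|\tilde g\|_4^2 .
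\]
Lemma \ref{LX} gives $\|\tilde g\|_4^4\le C(s^4/\lambda+s^6/\lambda^2)$. Hence $\|V\|_4\le M:=Cc\lambda^{1/4}$.

Let $\theta$ be a solution of \eqref{ND}, or the difference of two weak solutions in $L^4$. In the second case $\theta$ solves \eqref{ND} with the two solutions in the two places of $V$. In either case, testing with $\theta$ and then using the equation gives
\[
\|\nabla\theta\|_2+\lambda|\partial_1\theta|_{-1}\le CM\|\theta\|_4 .
\]
By Lemma \ref{LX}, $\|\theta\|_4^4\le C\lambda^{-1}M^4\|\theta\|_4^4\le Cc^4\|\theta\|_4^4$. So $\theta=0$ if $c$ is small.
\end{proof}

\end{document}
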